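# Subspace clustering in polynomial time using independent batches

Claude

*Autonomous unpublished manuscript*

## Abstract

We study subspace clustering in the semi-random model. The task is to recover $k$ unknown $r$-dimensional subspaces of $\mathbb R^n$ from unlabeled points, each drawn from the standard Gaussian distribution on one of them. Known polynomial-time guarantees require the subspaces to be far apart or generic. For arbitrary hyperplanes, the best bound that we know of is quasi-polynomial in $k$. We prove that, for every $r$ and every arrangement, the subspaces can be recovered exactly with $\mathrm{poly}(n,K,\log(2/\Delta))$ samples and arithmetic operations. Here $1/K$ is a lower bound on the mixing weights, and $\Delta$ is a lower bound on the distance between two subspaces. The proof gives each update its own batch of samples and shows that an update from a random starting point improves the current estimate with inverse-polynomial probability.

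## 1 Introduction

Let $S_1,\dots,S_k$ be distinct unknown subspaces of $\mathbb R^n$ with a known common dimension $1\le r<n$, and let $P_j$ be the orthogonal projection onto $S_j$. We observe independent unlabeled samples from

$$\sum_{j=1}^k p_j\,\mathcal N(0,P_j),\qquad p_j\ge 1/K, \tag{1}$$

where $K$ is known. Can the subspaces be found in time polynomial in $n$ and $K$, however they are arranged? After the samples are normalized, (1) is the semi-random model of Soltanolkotabi and Candès [18], a standard setting for the theory of subspace clustering. Applications are surveyed in [20].

The most popular methods compare data points with one another or alternate between assignment and fitting. They include sparse subspace clustering [9, 18], thresholding [11], greedy selection [15] and $K$-subspaces [22]. Their guarantees require the affinity between subspaces to be small, so many principal angles must be large. This excludes, for example, two subspaces that share all but one direction.

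Algebraic methods need no condition on the angles. However, generalized PCA [21] fits polynomials of degree $k$ in $n$ variables, and searching for $r+1$ dependent points takes about $K^r$ trials. The faster algorithm of [5] assumes a nondegenerate arrangement. Robust subspace recovery [10] needs an inlier fraction above $r/n$. List-decoding algorithms [1, 16] allow smaller fractions, but reaching small error takes time whose exponent grows with $K$.

The closest results concern hyperplanes, $r=n-1$. Chen, Li and Song [6] identified this as a hard case and obtained a running time with dependence $\exp(\tilde O(k^{0.6}))$ on $k$. Diakonikolas and Kane [7] made the dependence quasi-polynomial. Implicit moment estimation [13, 8] has since led to polynomial algorithms for several models described by $k$ vectors, including mixtures of linear regressions [4] and positive sums of ReLUs [3]. The compression step in [13, 8] uses the fact that the moment matrices have rank at most $k$, which fails for general subspaces.

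We show that (1) can be solved in polynomial time for every $r$ and every arrangement. To our knowledge, this is new even for hyperplanes. As in Zhang's analysis of phase retrieval [23], which builds on the resampling in [14], each update receives an independent batch, so its input can be treated as fixed. An exact Gaussian expectation and a variance bound then describe the update, and a weak correlation supplied by a random start can be increased step by step.

Section 2 gives the algorithm and deduces the main result from a statement about one update, Theorem 2.2. Section 3 proves that statement. The Appendix collects the Gaussian facts (G1)–(G5) used in the proofs.

## 2 Algorithm and Main Results

We write $|\cdot|$ for the Euclidean norm. The operator, Frobenius and Schatten norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{S_p}$. The vectors $g,g'$ are independent standard Gaussians. The positive numbers $c,C$ may change from line to line and depend only on parameters that we call constants. We count operations on real numbers, and we allow elementary functions, Gaussian sampling and eigendecompositions.

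The algorithm maintains a projection $P$ of rank $r$. Put $Q=I-P$, $Q_j=I-P_j$, and

$$A_j=QP_jQ,\quad B_j=PQ_jP,\quad X_j=PP_jQ,\quad a_j=\operatorname{tr}A_j,\quad b_j=\|A_j\|_F .$$

The matrices $A_j$, $B_j$ and $P_jQP_j$ have the same nonzero eigenvalues, namely the squared sines of the nonzero principal angles. We have

$$a_j=\tfrac12\|P-P_j\|_F^2,\quad b_j^2\le a_j,\quad X_jX_j^T=B_j-B_j^2,\quad P_j=P-B_j+X_j+X_j^T+A_j. \tag{2}$$

Define $\varphi=\min_j(a_j-b_j^2/4)\ge0$. We write $a_j(P')$ for the value of $a_j$ at another projection $P'$.

Let $\mathbb E_j$ denote expectation under the $j$-th component. For $0<\lambda\le1$, completing the square gives

$$\mathbb E_j\big[e^{-\lambda|Qx|^2/2}F(x)\big]=\det(I+\lambda A_j)^{-1/2}\,\mathbb E_{\mathcal N(0,\Sigma_j)}F,\qquad \Sigma_j=P_j(I+\lambda P_jQP_j)^{-1}. \tag{3}$$

Inspecting the eigenvalues shows that

$$\begin{gathered}\tfrac12P_j\preceq\Sigma_j\preceq P_j,\qquad \|P_j-\Sigma_j\|\le\lambda,\qquad \|P_j-\Sigma_j\|_F\le\lambda b_j,\\ \lambda a_j-\tfrac12\lambda^2b_j^2\le\log\det(I+\lambda A_j)\le\lambda a_j.\end{gathered} \tag{4}$$

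The main subroutine finds a vector almost orthogonal to one of the subspaces. It takes an integer accuracy parameter $N\ge1$. Set

$$m=\lceil\log(10nKN)\rceil ,$$

so that $e^{Cm}$ is polynomial in $n,K,N$. Candidates are assessed with two statistics, each computed on a fresh batch:

- $\Psi(P)$ is the empirical quantile of $|Qx|^2$ at level $e^{-m}/700$.
- $Z(P,\xi)$ is the empirical mean of $e^{-|Qx|^2/2}\cos\langle\xi,x\rangle$.

With $\varepsilon$ and $C_1$ from Theorem 2.2 below, put $C_2=C_1/\varepsilon$, $L_0=4(C_2+3)$ and $\rho_0=\sqrt{L_0m}$. A pair $(P,\xi)$ *passes* if $Z(P,\xi)\ge\frac12e^{-(C_2+2)m}$.

**Algorithm 1 (finding a normal vector).** Each round draws $e^{Cm}$ candidates by the procedures of Theorem 2.2, using new batches.

1. Let $P$ be any projection of rank $r$.
2. Draw candidates $P'$. If one has $\Psi(P')\le\Psi(P)-1$, adopt it together with its value of $\Psi$ and repeat this step, for at most $n+1$ rounds.
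3. Draw candidates $\xi$ of length $8\rho_0$, and keep one for which $(P,\xi)$ passes.
4. Repeat $2N$ times: draw candidates $(P',\xi')$, and adopt one that passes and has $|\xi'|\ge\frac32|\xi|$.

**Output:** $\xi/|\xi|$.

### 2.1 Main Result

**Theorem 2.1.** *There are an absolute constant $C$ and a randomized algorithm with the following property. Suppose that $\|P_j-P_l\|\ge\Delta$ for all $j\ne l$, where $0<\Delta\le1$. Given $r,K,\Delta$ and samples from (1), the algorithm uses at most $(2nK\log(2/\Delta))^C$ samples and operations. With probability at least $0.99$, it returns exactly the subspaces $S_1,\dots,S_k$.*

The quantity $\|P_j-P_l\|$ is the sine of the *largest* principal angle, so every family of distinct subspaces satisfies the assumption for some $\Delta$.

### 2.2 Sketch of the proof

The proof has three steps. First, a random update improves $P$ or $\xi$ with probability $e^{-Cm}$. Second, the two statistics recognize improvements, so Algorithm 1 finds a very accurate normal vector. Third, such a vector lets us discard some components and lower the ambient dimension, until one subspace remains.

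### 2.3 Step 1: random updates

We say that a procedure *proposes* an object with a given property if it uses at most $e^{Cm}$ fresh samples and operations, and its output has the property with probability at least $e^{-Cm}$.

Because the batches are independent, a bounded number of successive proposals is again a proposal. A member of a known set of size $e^{Cm}$ can be proposed by a uniform choice. We may therefore assume that a procedure knows $\lceil a_1\rceil$, or knows which of several cases occurs.

The numbering of the components is arbitrary, so the next theorem applies to each of them. In Theorem 2.2 and Lemma 2.3 the subspaces need not be distinct.

**Theorem 2.2.** *There are absolute constants $0<\varepsilon\le1/8$ and $C_1\ge100$ such that the following hold for all constants $L\ge1$ and $0<\delta<1$, and for every given projection $P$ of rank $r$.*

*(a) If $b_1^2\ge\max\{\varepsilon(a_1-\varphi),C_1m\}$, one can propose a rank-$r$ projection $P'$ with $a_1(P')\le a_1-b_1^2/2$.*

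*(b) If $b_1^2\le\varepsilon a_1$, $a_1\ge m/\varepsilon$ and $a_1-\varphi\le Lm$, one can propose a rank-$r$ projection $P'$ with $a_1(P')\le a_1/2$.*

*(c) If $a_1\le Lm$, then given $\xi$ and $\rho>0$ with $|P_1\xi|\le\rho$, one can propose a vector within $\delta\rho$ of $P_1\xi$.*

*(d) If $a_1\le Lm$, one can propose a unit vector $\xi$ with $|P_1\xi|\le\delta$.*

The proof is in Section 3. The costs may depend on $L$ and $\delta$, but $\varepsilon$ and $C_1$ do not.

### 2.4 Step 2: iterative improvement

**Lemma 2.3.** *Algorithm 1 uses $e^{Cm}$ samples and operations. With probability at least $1-1/N$, its output satisfies $\min_j|P_j\xi|\le2^{-N}$.*

*Proof.* We first determine what the statistics measure. Taking $\lambda=1/2$ in (3) and (4) gives $\mathbb Ee^{-|Qx|^2/4}\le e^{-\varphi/4}$. Hence

$$\Pr(|Qx|^2\le\varphi-20m)\le e^{-5m}\le e^{-m}/1400 .$$

By (G1), $\Pr(|Qx|^2\le a_j)\ge p_j/324\ge e^{-m}/324$ for every $j$. For a large enough batch we therefore have, with high probability,

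$$\varphi-20m\le\Psi(P)\le\min_ja_j. \tag{5}$$

Taking $\lambda=1$ gives

$$\sum_jp_je^{-(a_j+|P_j\xi|^2)/2}\le\mathbb EZ(P,\xi)\le\sum_jp_je^{-(a_j+|P_j\xi|^2)/4}.$$

Suppose that $Z$ is within $\frac14e^{-(C_2+2)m}$ of its mean. Then

$$\begin{aligned}&a_j\le C_2m\text{ and }|P_j\xi|^2\le m\text{ for some }j\ \Longrightarrow\ (P,\xi)\text{ passes},\\ &(P,\xi)\text{ passes}\ \Longrightarrow\ a_j+|P_j\xi|^2\le L_0m\text{ for some }j.\end{aligned} \tag{6}$$

There are at most $e^m$ rounds. Choose the number of candidates so that an available proposal is missed in a round with probability at most $e^{-3m}$. By Chebyshev's inequality, batches of size $e^{Cm}$ make (5) and (6) hold for all candidates in a round, except with probability $e^{-3m}$. We exclude these failures, whose total probability is at most $1/N$.

*Step 2 of the algorithm.* Let component 1 attain $\varphi$, and suppose that $a_1>C_2m$. If $b_1^2\ge C_1m$, part (a) gives $a_1(P')\le\varphi-b_1^2/4$. Otherwise part (b) applies with $L=C_1$ and gives $a_1(P')\le a_1/2\le\varphi-a_1/4$. In both cases (5) yields

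$$\Psi(P')\le\varphi-25m\le\Psi(P)-1 .$$

Since $0\le\Psi\le n$, this step ends with $\min_ja_j\le C_2m$.

*Step 3 of the algorithm.* Part (d) with $\delta=1/(8\sqrt{L_0})$, together with (6), gives a passing pair with $|\xi|=8\rho_0$.

*Step 4 of the algorithm.* Suppose that $(P,\xi)$ passes and $|\xi|\ge8\rho_0$. By (6), we can renumber the components so that $a_1\le L_0m$ and $|P_1\xi|\le\rho_0$. Part (c) with $\delta=1/(2\sqrt{L_0})$ proposes a vector $y$ such that $\xi'=2(\xi-y)$ satisfies

$$|P_1\xi'|\le\sqrt m,\qquad |\xi'|\ge2|\xi|-4\rho_0\ge\tfrac32|\xi| .$$

As long as $a_1>C_2m$, either (a) or (b) applies, according to whether $b_1^2\ge\varepsilon a_1$. It multiplies $a_1$ by at most $1-\varepsilon/2$. A bounded number of proposals thus gives $P'$ with $a_1(P')\le C_2m$, and $(P',\xi')$ passes.

Every round therefore finds a candidate to adopt. At the end, $|\xi|\ge2^N\rho_0$ and $\min_j|P_j\xi|\le\rho_0$. ∎

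### 2.5 Step 3: complete the proof

*Proof of Theorem 2.1.* Let $\kappa=(\Delta/(2nK))^{C'}$ for a large constant $C'$. Put $U=\lceil1000nK^2\rceil$ and $N=\lceil(2U+1)\log_2(1/\kappa)\rceil$.

One *stage* proceeds as follows. Run Algorithm 1 to obtain $\xi$, and choose $u$ uniformly from $\{1,\dots,U\}$. From now on, discard each sample with $|\langle\xi,x\rangle|>\kappa^{2u}$, and project the others onto $\xi^\perp$.

The intervals $(\kappa^{2u+1},\kappa^{2u-1})$ are disjoint. Hence, except with probability $K/U+1/N\le2K/U$, no $|P_j\xi|$ lies in the chosen interval and the set $J=\{j:|P_j\xi|\le\kappa^{2u+1}\}$ is nonempty.

On this event, a sample from a component in $J$ is discarded with probability at most $\kappa$. A sample from any other component is kept with probability at most $\kappa$.

For $j\in J$, the projected covariance has nonzero eigenvalues $1,\dots,1,1-|P_j\xi|^2$. The projected law is therefore within total variation $\kappa$ of the standard Gaussian on the projected subspace. The projection onto that subspace is within $\kappa$ of $P_j$ in operator norm.

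Consequently, with error at most $2\kappa$ per sample, the stage can be coupled to an ideal stage whose output follows a model of the form (1). This model has index set $J$, weights at least $1/K$, and ambient dimension smaller by one.

Consider the ideal process. After $n-r$ stages all surviving subspaces coincide. Their originals are within $2n\kappa<\Delta$ of each other, so exactly one component survives. The original versions of $r$ surviving samples almost surely span its subspace.

Remove all later samples lying in this subspace, which almost surely affects no other component, and start again in $\mathbb R^n$. Stop when a batch of $U$ fresh samples lies entirely in the subspaces already found.

There are at most $nK$ stages, so the ideal process fails with probability at most $0.003$. Each filtered sample costs at most $K$ draws on average. The expected total cost is thus at most $T=(nK\log(1/\kappa))^C$, and we stop the algorithm if its cost exceeds $1000T$. This adds $0.001$ to the failure probability. The coupling fails with probability at most $2000n\kappa T$, which is below $0.001$ when $C'$ is large. ∎

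### 2.6 Discussion

Only the directions of the samples matter, so the result also covers the usual form of the semi-random model.

**Corollary 2.4.** *Theorem 2.1 holds whenever, in the $j$-th component, $x/|x|$ is uniform on the unit sphere of $S_j$. On success, every sample is almost surely assigned to its correct cluster.*

*Proof.* Multiplying $x/|x|$ by an independent $\chi_r$ variable gives (1). Almost surely each sample lies in only one $S_j$. ∎

Besides the batch argument of [23], several ingredients have precedents. Building a small space of polynomials one degree at a time is due to Li and Liu [13]. It was generalized in [8], which also evaluates Hermite polynomials through complex Gaussian vectors. Using the Fourier transform to isolate the component with the smallest residual comes from [6], and Gaussian weights on samples appear in [4]. Rounding by random reweighting is used in [2], and filtering through successive hyperplanes in [19].

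Two further points allow us to treat arbitrary $r$. First, compression needs only positivity and a Hilbert–Schmidt bound, rather than low rank. The blocks $A_j$ and $B_j$ provide positivity even though $P_j-P$ is indefinite. Second, a covariance matrix can be recovered from the compressed space by differentiating at random points.

## 3 Proof of Theorem 2.2

We use three lemmas. Lemma 3.1 constructs positive measures whose moments can be estimated from a batch. Lemma 3.2 recovers a Gaussian component of such a measure. Lemma 3.3 applies this to estimate $PP_1\xi$.

Let $\mathcal H_d$ be the space of real homogeneous polynomials of degree $d$ in $n$ variables, with inner product

$$\langle f,h\rangle=\mathbb E f(\zeta)\overline{h(\zeta)},\qquad\zeta=(g+ig')/\sqrt2 .$$

Let $M\ge m$ be an integer. A finite positive measure $\nu$ on $\mathbb R^n$ is *accessible at level $M$* if, from one sample and private randomness, we can compute in $e^{CM}$ operations a pair $(\chi,w)\in\mathbb C\times\mathbb C^n$ such that the following hold for all $d$:

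- **(A1)** For $f\in\mathcal H_d$, we have $\mathbb E\chi f(w)=\int f\,d\nu$ and $\mathbb E|\chi f(w)|^2\le e^{C_0(d+M)}\|f\|^2$.
- **(A2)** The form $(f,h)\mapsto\int fh\,d\nu$ on $\mathcal H_d$ has Hilbert–Schmidt norm at most $e^{C_0(d+M)}$.

Here $C_0$ is an absolute constant, fixed by the next lemma. Accessibility does not require that we can sample from $\nu$.

**Lemma 3.1.** *Let $G\ge\max\{8m,a_1-\varphi\}$, $\lambda=m/G$ and $\beta=\lambda^{1/4}$. With $\Sigma_j$ as in (3), put*

$$\chi_0=e^{-\lambda(|Qx|^2-\lceil a_1\rceil)/2},\qquad\omega_j=p_j\mathbb E_j\chi_0,\qquad D_j=P-P\Sigma_jP .$$

*Then $0\preceq D_j\preceq I$, $\|D_j-B_j\|_F\le\lambda b_j$, and*

$$\omega_1\ge e^{-m},\qquad\omega_j\le p_je^{m-\lambda b_j^2/16}. \tag{7}$$

*The following measures are accessible at every level $M\ge m$:*

*(i) $\sum_j\omega_je^{-\xi^T\Sigma_j\xi/2}\,\mathcal N(\beta P\Sigma_j\xi,\beta^2D_j)$, for any given $\xi$;*

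*(ii) $\sum_j\omega_j\,\mathcal N(0,\beta^2H\Sigma_jH)$, where $H=B^{1/2}+Q$ for a given $0\preceq B\preceq P$ with $\|B\|_F\le2\sqrt G$;*

*(iii) $\sum_jp_j\,\mathcal N(0,Q_j)$, provided that $n-r\le M$.*

*In (ii), $\|H\Sigma_jH\|_F\le2\sqrt G+b_j$.*

**Lemma 3.2.** *For every $0<\delta<1$ there are constants $\theta=\theta(\delta)\in(0,1/2]$ and $C$ with the following property. Suppose that $\nu$ is accessible at level $M$ and $\nu\ge e^{-M}\mathcal N(\mu,D+D')$, where*

$$0\preceq D\preceq\theta I,\qquad|\mu|^2+\|D\|_F^2\le M,\qquad D'\succeq0,\qquad\operatorname{rank}D'\le M .$$

*Using $e^{CM}$ samples and operations, one can output a pair that, with probability at least $e^{-CM}$, satisfies $|\hat\mu-\mu|^2+\|\hat D-D\|_F^2\le\delta^2M$.*

**Lemma 3.3.** *Let $L\ge1$ and $0<\delta<1$ be constants, and suppose that $a_1-\varphi\le Lm$. Given $\xi$ and $\rho>0$ with $|P_1\xi|\le\rho$, one can propose a vector within $\delta\rho$ of $PP_1\xi$.*

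We prove the theorem from these lemmas, beginning with part (b), which fixes $\varepsilon$.

*Proof of Theorem 2.2(b).* Every $C$ in the error bounds of this proof is absolute.

Draw $u\sim\mathcal N(0,Q)$. By Markov's inequality, Gaussian concentration and $k\le e^m$, with probability at least $1/2$ we have

$$|P_1u|^2\le10a_1,\qquad|QP_1u|^2\le10b_1^2,\qquad|P_jQ_1u|\ge\|P_jQ_1Q\|_F-C\sqrt m\quad\text{for all }j.$$

Lemma 3.3 proposes $y$ within $\sqrt{\varepsilon a_1}$ of $PP_1u$. Then $\xi=u-y$ is within $C\sqrt{\varepsilon a_1}$ of $Q_1u$. Since $m\le\varepsilon a_1$, it follows that

$$|P_1\xi|^2\le C\varepsilon a_1,\qquad\|P_jQ_1Q\|_F^2\le C(|P_j\xi|^2+\varepsilon a_1). \tag{8}$$

We use $\xi$ to select the components close to the first. Apply Lemma 3.1 with $G=\lceil a_1\rceil$, and put $\eta=\sqrt{m/(\varepsilon G)}\,\xi$. Let $\pi$ be the probability vector proportional to $\omega_je^{-\eta^T\Sigma_j\eta/2}$. Its normalizing constant is at least $e^{-Cm}$, by (7) and (8). Jensen's inequality and (7) give

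$$\sum_j\pi_j\Big(\tfrac12\eta^T\Sigma_j\eta+\tfrac1{16}\lambda b_j^2\Big)\le\log\Big(e^{Cm}\sum_j\omega_je^{\lambda b_j^2/16}\Big)\le Cm. \tag{9}$$

In particular, $\sum_j\pi_j|P_j\xi|^2\le C\varepsilon a_1$ and $\sum_j\pi_jb_j^2\le Ca_1$. Block multiplication gives

$$PP_jQ_1Q=X_j-X_1+B_jX_1-X_jA_1 .$$

Here $\|X_jA_1\|_F\le b_1$, and (2) gives $\|B_jX_1\|_F^2=\operatorname{tr}(B_j^2X_1X_1^T)\le b_jb_1$. Together with (8), these bounds yield

$$\sum_j\pi_j\|X_j-X_1\|_F^2\le C\sqrt\varepsilon\,a_1. \tag{10}$$

By (3),

$$\frac{\mathbb E[\chi_0\cos\langle\eta,x\rangle\,xx^T]}{\mathbb E[\chi_0\cos\langle\eta,x\rangle]}=\sum_j\pi_j(\Sigma_j-\Sigma_j\eta\eta^T\Sigma_j).$$

The denominator is at least $e^{-Cm}$. Both integrands have second moments at most $e^{Cm}$, by (3) and (12) below. By Chebyshev's inequality, a fresh batch of size $e^{Cm}$ gives an estimate $T$ of this matrix with Frobenius error at most $1$, with probability at least $1/2$.

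By (4), (9) and (10), the matrix $PTQ-X_1$ is a sum of two terms. One has Frobenius norm at most $C\varepsilon^{1/4}\sqrt{a_1}$, and the other has nuclear norm at most $Cm$. Let $\hat X$ be the Frobenius projection of $PTQ$ onto $\{\|X\|\le1\}$, a convex set containing $X_1$. Then

$$\|\hat X-X_1\|_F^2\le\langle PTQ-X_1,\hat X-X_1\rangle\le C\varepsilon^{1/4}\sqrt{a_1}\,\|\hat X-X_1\|_F+Cm .$$

Thus $\|\hat X-X_1\|_F^2\le C\sqrt\varepsilon a_1$. By (2), the matrix $Y=P+\hat X+\hat X^T$ satisfies $\|Y-P_1\|_F^2\le C\sqrt\varepsilon a_1$.

A nearest rank-$r$ projection $P'$ to $Y$ has $\|P'-P_1\|_F\le2\|Y-P_1\|_F$. Hence $a_1(P')\le C\sqrt\varepsilon a_1\le a_1/2$ for a small absolute $\varepsilon$. ∎

*Proof of Theorem 2.2(a).* Propose the integer $G=\lceil b_1^2/\varepsilon\rceil$. Then $G\ge a_1-\varphi$ and $\varepsilon G/2\le b_1^2\le G$. Let $\gamma<1$ be a small constant, fixed below in terms of $\varepsilon$. Choose $C_1$ so large that $\lambda\le\gamma/2$ and $\beta^2\le\theta(\gamma/8)$.

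Apply Lemma 3.2 to measure (i), with $\xi=0$, $D'=0$, $M=16m$ and accuracy $\gamma/8$. Divide the resulting matrix by $\beta^2$ and project it onto $\{0\preceq B\preceq P\}$. Call the result $B$. Apply the lemma again, with the same parameters and fresh batches, to measure (ii), and divide by $\beta^2$ to obtain $S$. The two target covariances have squared Frobenius norms at most $4m$ and $9m$, so the lemma applies. By (4), we have proposed matrices with

$$\|B-B_1\|_F\le\gamma\sqrt G,\qquad\|S-HP_1H\|_F\le\gamma\sqrt G .$$

Let $\mathcal C=\{Y:0\preceq Y\preceq I,\ \operatorname{tr}Y=r\}$. Since $P_1\in\mathcal C$, the projected subgradient method finds in polynomial time a matrix $Y\in\mathcal C$ with

$$\|P(I-Y)P-B\|_F+\|HYH-S\|_F\le3\gamma\sqrt G .$$

We claim that

$$\|Y-P_1\|_{S_4}\le\sigma:=C\sqrt\gamma\,G^{1/4}. \tag{11}$$

The two diagonal blocks of $Y-P_1$ have operator norm at most $1$ and Frobenius norm at most $4\gamma\sqrt G$. They therefore satisfy this bound.

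For the block $X=P(Y-P_1)Q$, we have $\|B^{1/2}X\|_F\le4\gamma\sqrt G$. Also $X=PQ_1Q-P(I-Y)Q$, so

$$XX^T\preceq2B_1+2P(I-Y)P=4B+R,\qquad\|R\|_F\le8\gamma\sqrt G .$$

Taking the inner product with $XX^T$ gives $\|X\|_{S_4}^4\le64\gamma^2G+8\gamma\sqrt G\|X\|_{S_4}^2$. This proves (11).

Now maximize the concave function

$$J(W)=\langle W-P,Y\rangle-\sigma\|W-P\|_{S_{4/3}}$$

over $\mathcal C$, to additive accuracy $1$. By (11) and Hölder's inequality, $J(W)\le\langle W-P,P_1\rangle$.

To bound the maximum from below, put $E=P_1-P$. The matrix $E^2=A_1+B_1$ lies between $0$ and $I$ and commutes with $P$ and $P_1$. Moreover, $\operatorname{tr}E^3=\operatorname{tr}A_1^2-\operatorname{tr}B_1^2=0$. Therefore

$$W_0=P+E^3=(I-E^2)P+E^2P_1\in\mathcal C .$$

Since $E^2P_1=P_1EP_1=P_1QP_1$, we have $\langle E^3,P_1\rangle=b_1^2$. We also have $\|E^3\|_{S_{4/3}}=(2b_1^2)^{3/4}$. For $\gamma$ small in terms of $\varepsilon$,

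$$J(W_0)\ge b_1^2-2\sigma(2b_1^2)^{3/4}\ge\tfrac34b_1^2 .$$

The computed $W$ thus satisfies $\langle W-P,P_1\rangle\ge b_1^2/2$.

Write its vector of eigenvalues as a convex combination of at most $n$ zero-one vectors, each with $r$ ones. This expresses $W$ as a convex combination of at most $n$ rank-$r$ projections. One of them has $\langle P',P_1\rangle\ge\langle W,P_1\rangle$, and we propose it by a uniform choice. The conclusion follows from $a_1(P')=r-\langle P',P_1\rangle$. ∎

*Proof of Theorem 2.2(c).* Lemma 3.3 proposes $PP_1\xi$ to accuracy $\delta\rho/2$. A single sample proposes $QP_1\xi$, as follows.

Put $s=2\sqrt{2Lm}/\delta$ and $v=sP_1\xi/\rho\in S_1$. The symmetric set $\{x\in S_1:|Qx|^2\le2Lm\}$ has Gaussian measure at least $1/2$. By symmetry and the formula for a shifted Gaussian density, its translate by $v$ has measure at least $e^{-s^2/2}/2$.

So with probability at least $e^{-m-s^2/2}/2$, a sample satisfies $|(\rho/s)Qx-QP_1\xi|\le\delta\rho/2$. Add the two proposals. ∎

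*Proof of Theorem 2.2(d).* The sum of $|P_1\xi|^2$ over an orthonormal basis of the range of $Q$ is $a_1$. If $n-r\ge Lm/\delta^2$, one of these basis vectors works.

Otherwise, let $M=4\lceil Lm/\delta^2\rceil$, and fix $\mu\in S_1^\perp$ with $|\mu|^2=M/4$. Comparing densities gives

$$\mathcal N(0,Q_1)\ge2^{-(n-r)/2}e^{-|\mu|^2}\mathcal N(\mu,Q_1/2).$$

Thus Lemma 3.2 applies to measure (iii), with $D=0$, $D'=Q_1/2$ and accuracy $\delta/8$. It proposes $\hat\mu$ with $|\hat\mu-\mu|\le\delta|\mu|/4$. Take $\xi=\hat\mu/|\hat\mu|$. ∎

### 3.1 Proof of Auxiliary Lemmas for Theorem 2.2

*Proof of Lemma 3.1.* The statements about $D_j=B_j+P(P_j-\Sigma_j)P$ follow from (4), as does $\omega_1\ge p_1\ge e^{-m}$. By the choice of $G$, we have $\lceil a_1\rceil-a_j\le2G-b_j^2/4$. Since $2\lambda\le1/4$, (4) gives

$$\mathbb E_j\chi_0^{\,t}\le e^{t(m-\lambda b_j^2/16)},\qquad t=1,2. \tag{12}$$

This proves (7). For (ii), note that $\|H\|\le1$ and

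$$\|H\Sigma_jH\|_F\le\|HP_jH\|_F=\|P_j(B+Q)P_j\|_F\le2\sqrt G+b_j .$$

Next consider one Gaussian $\mathcal N(\mu,D)$ with $D\preceq I$, and let $w,w'$ be independent draws from it. By (G2),

$$\|\langle w,w'\rangle\|_{L^{2d}}\le C(|\mu|^2+\|D\|_F^2+d).$$

By (G4) and the inequality $y^d/d!\le64^de^{y/64}$, the form in (A2) for this Gaussian has Hilbert–Schmidt norm

$$\frac{(\mathbb E\langle w,w'\rangle^{2d})^{1/2}}{d!}\le C^d\exp\Big(\frac{|\mu|^2+\|D\|_F^2}{64}\Big). \tag{13}$$

In (i), the squared norm of the $j$-th mean is at most $\xi^T\Sigma_j\xi$. The squared Frobenius norms of the covariances in (i), (ii) and (iii) are at most $4\lambda b_j^2$, $8m+2\lambda b_j^2$ and $M$, respectively. Summing (13) with the weights and using (7) proves (A2).

For (A1), the three pairs are

$$\big(\chi_0e^{-i\langle\xi,x\rangle},\ \beta P(g+ix)\big),\qquad(\chi_0,\ \beta Hx),\qquad(1,\ g+ix).$$

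For $x\sim\mathcal N(0,\Sigma)$ we have

$$\mathbb E\,e^{-i\langle\xi,x\rangle+\langle z,P(g+ix)\rangle}=e^{-\xi^T\Sigma\xi/2}\,e^{\langle z,P\Sigma\xi\rangle+z^T(P-P\Sigma P)z/2}.$$

Comparing coefficients of $z$ and using (3) shows that the first pair is unbiased. The same identity with $P=I$ and $\xi=0$ handles the third pair, and (3) alone handles the second.

For the second moments, $|\chi|^2=\chi_0^2$ replaces $\lambda$ by $2\lambda$ in (3). The bounds on the covariances remain valid.For the second pair, (12) and (13) now finish the proof. For the first and third, write $w=w_0+w_1$ with independent summands. Here $w_0$ is a real centered Gaussian vector with the covariance of the corresponding component, and $w_1$ is a circular complex Gaussian vector with covariance at most $2I$. Jensen's inequality and the orthogonality of monomials give

$$\mathbb E|f(w)|^2\le\mathbb E|f(w_0+\sqrt2\zeta)|^2=\sum_\alpha\frac{2^{|\alpha|}}{\alpha!}\,\mathbb E(\partial^\alpha f(w_0))^2 .$$

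Apply (13) to each derivative, and use $\sum_\alpha2^{|\alpha|}\|\partial^\alpha f\|^2/\alpha!=3^d\|f\|^2$. Summing with the weights from (12) proves (A1). ∎

Let $e_d(\mu,D)$ be the part of degree $d$ in the power series $\exp(\langle\mu,z\rangle+z^TDz/2)$. To prove Lemma 3.2, we first construct a small space that nearly contains this polynomial. Each degree uses a separate batch.

**Lemma 3.4.** *Assume the hypotheses of Lemma 3.2 with $\theta=1/2$, and let $C_3,C_4\ge1$ be constants. Using $e^{CM}$ samples and operations, one can compute families $\mathcal F_d\subset\mathcal H_d$, for $d\le C_3M$, such that the following hold with probability at least $1/2$.*

- *Each family has at most $e^{CM}$ members. Each member has norm at most $2$ and can be evaluated in $e^{CM}$ operations.*
- *The polynomial $e_d(\mu,D)$ is within $e^{-C_4M}$ of a linear combination of $\mathcal F_d$ whose coefficients are at most $2e^M$ in absolute value.*

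*Proof.* Write $e_d=e_d(\mu,D)$ and $\mathcal K(f,h)=\int fh\,d\nu$. By (G5), $\|e_d\|\le e^M$. We first show that

$$\langle h,e_d\rangle^2\le e^M2^{d+M}\,\mathcal K(h,h),\qquad h\in\mathcal H_d. \tag{14}$$

For $w'\sim\mathcal N(0,D')$, put $q(w')=\mathbb E_{w\sim\mathcal N(\mu,D)}h(w+w')$. Then $q(0)=\langle h,e_d\rangle$, and Jensen's inequality gives $\mathbb Eq^2\le e^M\mathcal K(h,h)$. The polynomial $q$ has degree at most $d$ in at most $M$ standard Gaussian variables. Its expansion therefore contains at most $2^{d+M}$ orthonormal Hermite polynomials, each bounded by $1$ in absolute value at the origin. Cauchy–Schwarz proves (14).

Let $0<\eta\le1/3$ be fixed below, and put $J=\lceil e^{2C_0(C_3+1)M}/\eta^2\rceil$. Start with $V_{-1}=0$ and $V_0=\mathbb R$. Given the earlier spaces, each of dimension at most $J$, let

$$W_d=\operatorname{span}\{z_lf:f\in V_{d-1}\}+\operatorname{span}\{z_lz_{l'}f:f\in V_{d-2}\},$$

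where $l,l'$ range over $1,\dots,n$.

On $W_d$, estimate $\mathcal K$ by averaging $\operatorname{Re}\chi f(w)h(w)$ over a new batch. Estimate the inner product by averaging $\operatorname{Re}f(\zeta)\overline{h(\zeta)}$ over new Gaussian vectors. Call these forms $\mathcal K'$ and $\langle\cdot,\cdot\rangle'$.

Conditionally on the past, $W_d$ is fixed and has dimension at most $2n^2J$. In an orthonormal basis of $W_d$, each matrix entry is estimated without bias and with variance at most $e^{CM}$ per draw, by (A1) and (G1). Chebyshev's inequality shows that $e^{CM}J^2/\eta^2$ draws per degree suffice for both forms to have error at most $\eta\|f\|\|h\|$ on every $W_d$, with probability at least $1/2$.

Let $\mathcal F_d$ consist of the top $J$ eigenvectors of $\mathcal K'$ relative to $\langle\cdot,\cdot\rangle'$, normalized in that inner product. If $\dim W_d<J$, take all of them. Let $V_d$ be their span.

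By (A2), the $(J+1)$-st eigenvalue of $\mathcal K$ on $W_d$ is at most $\eta$. By the min–max principle, every $h\in W_d$ that is $\langle\cdot,\cdot\rangle'$-orthogonal to $V_d$ satisfies $\mathcal K(h,h)\le5\eta\|h\|^2$.

Write the orthogonal projection of $e_d$ onto $W_d$ as $f+h$, with $f\in V_d$ and $h$ of this kind. Then (14) gives

$$\tfrac23\|h\|^2\le\langle h,f+h\rangle'\le|\langle h,e_d\rangle|+\eta e^M\|h\|\le e^{CM}\sqrt\eta\,\|h\| .$$

Hence $\operatorname{dist}(e_d,V_d)\le\operatorname{dist}(e_d,W_d)+e^{CM}\sqrt\eta$, where $C$ depends only on $C_3$.

Euler's identity gives $d\,e_d=\langle\mu,z\rangle e_{d-1}+(z^TDz)e_{d-2}$. By the multiplication bounds in (G4), the distances $\epsilon_d=\operatorname{dist}(e_d,V_d)$ satisfy

$$\epsilon_d\le C\big(1+\sqrt{M/d}\big)\max(\epsilon_{d-1},\epsilon_{d-2})+e^{CM}\sqrt\eta .$$

Since $\sum_{d\le C_3M}\sqrt{M/d}\le2\sqrt{C_3}\,M$, we obtain $\epsilon_d\le e^{CM}\sqrt\eta$. Choose $\eta=e^{-C'M}$ with $C'$ large enough.

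The bounds on norms and coefficients follow by comparing the two inner products. Each polynomial is stored through its coefficients in the spanning set of $W_d$, so all of them can be evaluated recursively within the stated cost. ∎

*Proof of Lemma 3.2.* Start with $(\hat\mu,\hat D)=(0,0)$. We will maintain $0\preceq\hat D\preceq\theta I$. Put

$$u=\mu-\hat\mu,\qquad R=D-\hat D,\qquad\mathrm{err}=|u|^2+\|R\|_F^2,$$

so that $\|R\|\le\theta$. We show that if $\delta^2M<\mathrm{err}\le M$, then one random update lowers $\mathrm{err}$ by $cM$ with probability at least $e^{-CM}$. The lemma follows by performing a uniformly random number of updates between $0$ and $\lceil1/c\rceil$, each with new batches.

The constants $s_0,C_3,C_4,s_1,\tau,\theta$ below are chosen in this order and depend only on $\delta$. In particular, we require $\theta\le\frac12\max(2s_0,s_1)^{-2}$, so that every use of (G5) is valid.

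*Choosing a degree.* Let $v_d=e_d(u,R)$ and $\Lambda(s)=\sum_ds^{2d}\|v_d\|^2$. For $1\le s\le(2\theta)^{-1/2}$, (G5) gives

$$e^{s^2\delta^2M/2}\le\Lambda(s)\le e^{2s^4M}.$$

Choose $s_0\ge1$ with $s_0^2\delta^2/2\ge2\log s_0+4$, and put $C_3=\lceil32s_0^4\rceil$.

The terms of $\Lambda(s_0)$ with $d<M$ sum to at most $s_0^{2M}\Lambda(1)\le e^{-2M}\Lambda(s_0)$. Those with $d>C_3M$ sum to at most $4^{-C_3M}\Lambda(2s_0)\le1$. Since $\Lambda(s_0)\ge e^{4M}$, some $d\in[M,C_3M]$ has $\|v_d\|\ge e^{-CM}$.

*Choosing a polynomial.* The polynomials $\hat v_l=e_l(-\hat\mu,-\hat D)$ are known, can be evaluated by Euler's identity, and have norm at most $e^{4M}$. Moreover,

$$v_d=\sum_{l\le d}\hat v_{d-l}\,e_l(\mu,D).$$

Apply Lemma 3.4 with $C_4$ large. By (G4), $v_d$ is within $\|v_d\|/2$ of a linear combination of the products $\hat v_{d-l}f$, $f\in\mathcal F_l$. The number of products, their norms and the coefficients are all at most $e^{CM}$. Taking the inner product with $v_d$ shows that one nonzero product $h$ satisfies

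$$|\langle h,v_d\rangle|\ge e^{-CM}\|h\|. \tag{15}$$

Choose $d$ and the product uniformly at random. They satisfy (15) with probability at least $e^{-CM}$.

*Choosing a random point.* For $z\in\mathbb C^n$, let $\Gamma(z)=\mathbb E|h(z+g+ig')|^2>0$. Differentiate with respect to the real part of $z$, and put

$$y=\frac{\nabla\Gamma}{\Gamma}=\frac{\mathbb E[|h|^2g]}{\Gamma},\qquad Y=\frac{\nabla^2\Gamma}{\Gamma}=\frac{\mathbb E[|h|^2(gg^T-I)]}{\Gamma},$$

where $h$ is evaluated at $z+g+ig'$. By (G2) and (G3), for every $z$ and every symmetric $W$,

$$|y|\le C\sqrt d,\qquad|\langle Y,W\rangle|\le C(\sqrt d\,\|W\|_F+d\|W\|). \tag{16}$$

Let $\mathbb P_s$ be the law of $z$ with independent real and imaginary parts $\mathcal N(su,I+s^2R)$ and $\mathcal N(0,I)$. Put $\Phi(s)=\int\Gamma\,d\mathbb P_s$. Then $\Phi(0)=4^d\|h\|^2$. Jensen's inequality and (G5) give $\Phi(s)\ge s^{2d}\langle h,v_d\rangle^2$.

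By (15) and $d\ge M$, there is a constant $s_1\ge1$ with $\Phi(s_1)\ge e^{2M}\Phi(0)$. Some $s\in[0,s_1]$ therefore has $\Phi'(s)/\Phi(s)\ge2M/s_1$. Differentiating the Gaussian expectation gives

$$\Phi'(s)=\int T\,\Gamma\,d\mathbb P_s,\qquad T=\langle y,u\rangle+s\langle Y,R\rangle .$$

By (16), $|T|\le CM$. The event $\mathcal E=\{T\ge M/s_1\}$ thus has probability at least $c$ under $\Gamma\,d\mathbb P_s/\Phi(s)$. Two applications of Cauchy–Schwarz, the first with (G1) and the second with (G5), give

$$c^2\le9^d\,\mathbb P_s(\mathcal E)\le9^d\big(\Lambda(s_1)\,\mathbb P_0(\mathcal E)\big)^{1/2}.$$

So a point drawn from the *known* law $\mathbb P_0$ lies in $\mathcal E$ with probability at least $e^{-CM}$. At such a point, either $\langle y,u\rangle\ge M/(2s_1)$ or $\langle Y,R\rangle\ge M/(2s_1^2)$.

*The update.* Toss a coin to choose between the two cases. In the first, replace $\hat\mu$ by $\hat\mu+\tau y$. The change in $\mathrm{err}$ is at most $-\tau M/s_1+C\tau^2d$.

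In the second, replace $\hat D$ by the Frobenius projection of $\hat D+\tau Y$ onto the matrices between $0$ and $\theta I$. Write the result as $\hat D+W$, so that $\|W\|\le\theta$. The projection inequality $\langle\tau Y-W,R-W\rangle\le0$ and (16) give

$$\|R-W\|_F^2-\|R\|_F^2\le-\|W\|_F^2-2\tau\langle Y,R-W\rangle\le-\frac{\tau M}{s_1^2}+C\tau^2d+C\tau\theta d .$$

Since $d\le C_3M$, both changes are at most $-cM$ once $\tau\le1$ and $\theta$ are small enough.

Finally, by (G1) and Chebyshev's inequality, $e^{CM}$ Gaussian draws estimate $y$ and $Y$ to any fixed constant accuracy with probability at least $1/2$. Both updates are $1$-Lipschitz in these quantities, so a sufficiently small accuracy preserves half of the decrease. ∎

*Proof of Lemma 3.3.* Apply Lemma 3.1 with $G=8Lm/\delta$. Then $\lambda=\delta/(8L)$ and $\beta$ are constants, and $b_1^2\le4(a_1-\varphi)\le4G$.

Put $\delta_0=\beta\delta/4$, $\theta=\theta(\delta_0)$ and $M=\lceil32m/\theta^2\rceil$. Rescale $\xi$ and $\rho$ together so that $\rho=\sqrt M/2$.

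The first component of measure (i) has weight at least $e^{-m-M/8}\ge e^{-M}$. Its mean $\mu=\beta P\Sigma_1\xi$ satisfies $|\mu|^2\le M/4$, and its covariance has squared Frobenius norm at most $16m$. Split this covariance spectrally as $D+D'$, with the eigenvalues above $\theta$ placed in $D'$. Then $\operatorname{rank}D'\le16m/\theta^2\le M$.

Lemma 3.2 with accuracy $\delta_0$ proposes $\hat\mu$ with $|\hat\mu/\beta-P\Sigma_1\xi|\le\delta\rho/2$. By (4), $|(P_1-\Sigma_1)\xi|=|(P_1-\Sigma_1)P_1\xi|\le\lambda\rho\le\delta\rho/2$. Thus $\hat\mu/\beta$ is the required vector. ∎

## 4 Summary and Future Directions

We have shown that noiseless semi-random subspace clustering with a common dimension can be solved exactly in polynomial time, for every dimension and every arrangement of the subspaces. The exponent is large and we have not optimized it, so the result concerns complexity rather than a practical method.

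The proof leaves three extensions open. Equal dimensions are used to give $A_j$ and $B_j$ the same spectrum. Uniformity within each subspace is used to keep the reweighted covariances below the identity. The final filtering step uses the absence of noise. It would also be interesting to know whether a simple iteration, such as $K$-subspaces with random restarts, has a comparable guarantee.

## 5 Appendix

We record the Gaussian facts used above.

**(G1) Hypercontractivity** [12, Chapter 5]. A polynomial $f$ of degree at most $d$ in jointly Gaussian variables satisfies $\|f\|_{L^p}\le(p-1)^{d/2}\|f\|_{L^2}$ for $p\ge2$. The complex-valued case follows by treating the real and imaginary parts separately.

If $Y\ne0$ is a real centered quadratic polynomial, then $\|Y\|_{L^2}\le9\,\mathbb E|Y|\le18\|Y\|_{L^2}\Pr(Y\le0)^{1/2}$. Hence $\Pr(Y\le0)\ge1/324$.

**(G2) Hanson–Wright inequality** [17], in moment form. For every real matrix $W$ and $p\ge2$,

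$$\|g^TWg-\operatorname{tr}W\|_{L^p}\le C(\sqrt p\,\|W\|_F+p\|W\|).$$

Also $\|\langle u,g\rangle\|_{L^p}\le\sqrt p\,|u|$.

**(G3) Reweighting.** If $f$ is as in (G1) with $d\ge1$, then every random variable $Y$ satisfies

$$\mathbb E|f|^2|Y|\le3\|Y\|_{L^{2d}}\,\mathbb E|f|^2 .$$

Indeed, $\varrho=|f|^2/\mathbb E|f|^2$ has $\|\varrho\|_{L^1}=1$ and $\|\varrho\|_{L^2}\le3^d$. Interpolation gives $\|\varrho\|_{L^{2d/(2d-1)}}\le3$, and Hölder's inequality applies.

**(G4) The polynomial inner product.** Monomials are orthogonal, with $\|z^\alpha\|^2=\alpha!$. Consequently, for $\ell_w(z)=\langle w,z\rangle$ with $w$ real and for $f\in\mathcal H_d$,

$$f(w)=\langle f,\ell_w^d\rangle/d!,\qquad\langle\ell_w^d,\ell_{w'}^d\rangle=d!\,\langle w,w'\rangle^d .$$

By (G1), $\|fh\|\le3^{(\deg f+\deg h)/2}\|f\|\|h\|$. If $\deg f\le d$ and $d\ge1$, then (G2) and (G3) give

$$\|\ell_\mu f\|\le C\sqrt d\,|\mu|\,\|f\|,\qquad\|(z^TDz)f\|\le C(\sqrt d\,\|D\|_F+d\|D\|)\|f\| .$$

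**(G5) Moments and likelihood ratios.** Suppose that a real or complex Gaussian vector $w$ satisfies $\mathbb Ee^{\langle z,w\rangle}=e^{\langle u,z\rangle+z^TRz/2}$, with $u$ and $R$ real. Comparing coefficients gives $\mathbb Ef(w)=\langle f,e_d(u,R)\rangle$ for $f\in\mathcal H_d$. Note also that $e_d(su,s^2R)=s^de_d(u,R)$.

Now let $\|R\|\le1/2$, and let $\mathcal L$ be the density of $\mathcal N(u,I+R)$ with respect to $\mathcal N(0,I)$. The Hermite coefficients of $\mathcal L$ are the Taylor coefficients of $e^{\langle u,z\rangle+z^TRz/2}$. Parseval's identity and a Gaussian integral give

$$\sum_d\|e_d(u,R)\|^2=\mathbb E\mathcal L(g)^2=\det(I-R^2)^{-1/2}e^{u^T(I-R)^{-1}u}.$$

The logarithm of this quantity lies between $\frac12(|u|^2+\|R\|_F^2)$ and $2(|u|^2+\|R\|_F^2)$.
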